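\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\begin{document}

\title{Rational points on random hypersurfaces of general type}
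\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Poonen and Voloch conjectured that almost all hypersurfaces of degree $d\geq n+2$ in $\bP^n$ have no rational point. Starting from the Bombieri--Lang conjecture, whose proof has recently been announced, we prove this for $n\leq 4$, for $d\geq 3n/2$, and for $d\geq(1+\ep)n$ when $n$ is large. The result holds over every number field and with a power saving. It follows from a version of Hilbert's irreducibility theorem for families of arbitrary dimension, together with an unconditional theorem on the subvarieties of the generic hypersurface.
\end{abstract}
\tableofcontents

\section{Introduction}

A Diophantine equation of large degree chosen at random is expected to have no solution. Poonen and Voloch \cite[Conjecture 2.2]{PV} made this precise as follows: \emph{if $d\geq n+2$, then the hypersurfaces of degree $d$ in $\bP^n_{\bQ}$ which have a rational point form a set of density zero, when ordered by height.} They also showed that a positive proportion of these hypersurfaces is everywhere locally soluble, so the conjecture cannot be explained by congruences.

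The companion conjecture for $d\leq n$ was proved by Browning, Le Boudec and Sawin \cite{BLS}, except for cubic surfaces. On the general type side, Bhargava \cite{Bha} and Poonen and Stoll \cite{PS} proved that the proportion of hyperelliptic curves with an unexpected rational point tends to zero as the genus grows. We know of no pair $(n,d)$ with $n\geq 2$ for which the conjecture above is established in the literature.

Our arithmetic input is the Bombieri--Lang conjecture in its weak form.
\begin{quote}
(BL) \emph{Over any number field, the rational points of a positive dimensional variety of general type are not Zariski dense.}
\end{quote}
Two proofs of (BL) were announced in 2026, one by Alp\"oge and a collaborator and one by OpenAI; see the introduction of \cite{GHX}. We have not verified them, and we keep (BL) as an explicit hypothesis wherever it is used. Caporaso, Harris and Mazur \cite{CHM}, followed by Abramovich and Voloch \cite{AV} and Abramovich \cite{Abr}, deduced from (BL) uniform bounds for rational points in families. Such bounds do not say that any fibre is without points. Our main result is the following.

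\begin{theointro}\label{thmA}
Assume {\rm (BL)}. For every $\ep>0$ there is an integer $n_0(\ep)$ with the following property. Let $n\geq 2$ and $d\geq n+2$, and suppose that
\begin{equation}\label{range}
2d\geq 3n,\qquad\text{or}\qquad n\geq n_0(\ep)\ \text{ and }\ d\geq(1+\ep)n.
\end{equation}
Then for every number field $k$ there is $\delta>0$ such that, among the hypersurfaces of degree $d$ in $\bP^n_k$ of height at most $T$, the proportion having a $k$-point is $O(T^{-\delta})$.
\end{theointro}

This covers the whole conjecture for curves, surfaces and threefolds, and all degrees $d\geq n+o(n)$ in large dimension. It does not cover every pair: the first one left open is $(n,d)=(5,7)$.

In Section \ref{SecFamilies} we prove the arithmetic half of Theorem \ref{thmA}, which is valid for any family. We say that a geometrically integral variety over a field $K$ \emph{has a quotient of general type} if it admits a dominant rational map, defined over $K$, to a positive dimensional variety of general type. In particular a point has no such quotient. By Schanuel's theorem, $\bP^m(k)$ has $\asymp T^{m+1}$ points of height at most $T$. We call a subset \emph{negligible} if it has $O(T^{m+1-\delta})$ such points for some $\delta>0$.

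\begin{theointro}\label{thmB}
Assume {\rm (BL)}. Let $f:U\to\bP^m$ be a morphism of quasi-projective varieties over a number field $k$, and let $K=k(\bP^m)$. Suppose that every geometrically integral subvariety of the generic fibre $U_K$ has a quotient of general type. Then $f(U(k))$ is negligible.
\end{theointro}

For generically finite $f$ this is Hilbert's irreducibility theorem. In general it is an arithmetic counterpart of the theorem of Graber, Harris, Mazur and Starr \cite{GHMS}, by which a family with a section over every curve contains a subfamily with rationally connected fibres. As in their work, we test the family on general curves of large degree.

In Section \ref{SecGeneric} we prove the geometric half, which does not depend on (BL).

\begin{theointro}\label{thmC}
Let $n\geq 2$ and $d\geq n+2$ satisfy \eqref{range}. Let $X_K\subset\bP^n_K$ be the generic hypersurface of degree $d$, where $K$ is the function field over $k$ of the space of hypersurfaces. Then every geometrically integral subvariety of $X_K$ has a quotient of general type.
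\end{theointro}

When $d$ is at least about $2n$, all positive dimensional subvarieties of a very general hypersurface are of general type, by the work of Ein \cite{Ein}, Voisin \cite{Voi} and Pacienza \cite{Pac}. For smaller $d$ this fails because of lines. For $2d\geq 3n$ we use the method by which Voisin, Pacienza, and Clemens and Ran \cite{CR} attach a line to a general point of a subvariety. Below $3n/2$, curves of higher degree appear, and we construct them by means of Harder--Narasimhan filtrations.

In Section \ref{SecApplications} we deduce Theorem \ref{thmA} and give two further applications.

\medskip
\emph{Notation and conventions:} Throughout, $k$ is a number field and the height is the multiplicative height relative to $k$. A variety is of general type if it is geometrically integral and a smooth projective model has big canonical class. For divisor classes, $D\geq D'$ means that $D-D'$ is linearly equivalent to an effective divisor. Pull-backs are often omitted from the notation. We write $\bP^n$ for the space of lines in $V=k^{n+1}$ and $S=\bigoplus S_j$ for its homogeneous coordinate ring. We identify $S_d^*$ with $S^dV$, so that $x^d$ is evaluation at $x$. The forms of degree $j$ vanishing on $\Gamma$ are denoted by $I_\Gamma(j)$.

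\section{Rational points in families}\label{SecFamilies}

\subsection{Statements}

Theorem \ref{thmB} reduces to the following statement.

\begin{proposition}\label{PropAverage}
Assume {\rm (BL)}. Let $Z$ be a smooth projective variety over $k$, and let $f:Z\to\bP^m$ be a morphism whose generic fibre is positive dimensional and of general type. Then there is a dense open subset $Z^\circ\subset Z$ such that $f(Z^\circ(k))$ is negligible.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PropAverage} $\Rightarrow$ Theorem \ref{thmB}]
The hypothesis passes to subvarieties of $U$. By Noetherian induction we may assume that $U$ is integral, and it suffices to find a dense open subset of $U$ whose rational points have negligible image. This is clear if $f$ is not dominant.

If $U_K$ is not geometrically integral, then on a dense open subset $f$ factors through an integral generically finite cover of $\bP^m$ of degree at least $2$. The image of the rational points is then thin, hence negligible by the theorem of Cohen and Serre \cite[\S 13.1]{Ser}.

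Otherwise $U_K$ has a quotient of general type. Thus $U$ dominates, over $\bP^m$, a variety $Z$ as in Proposition \ref{PropAverage}, and we take the preimage of $Z^\circ$.
\end{proof}

In the rest of this section, $f:Z\to\bP^m$ is as in Proposition \ref{PropAverage}, and $E_r=f_*\omega_{Z/\bP^m}^{\otimes r}$.

\subsection{Restriction to rational curves}

\begin{lemma}\label{LemDichotomy}
Either $Z$ has a quotient of general type over $k$, or there is $r\geq 2$ such that the $r$-canonical map of the generic fibre is birational and $E_r$ is ample on a general line.
\end{lemma}

\begin{proof}
Let $L$ be the generic line. Then $Z_L=f^{-1}(L)$ is smooth and $E_r|_L=f_*\omega_{Z_L/L}^{\otimes r}$. This bundle is nef \cite{Kaw}, and for $r\geq 2$ it is ample as soon as its degree is positive \cite[Theorem 0.1]{EV}.

Fix $r_0\geq 2$ for which the $r_0$-canonical map of the generic fibre is birational. If the second alternative fails, then every $E_{jr_0}|_L$ is nef of degree zero, hence trivial. The multiplication maps between these bundles are then constant, so the $r_0$-canonical images of the fibres of $Z_L\to L$ are constant. Thus $Z_L$ is birational over $L$ to a product.

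Spreading out, we find that for a general $b\in\bP^m(k)$ and the generic line $L$ through $b$, the variety $Z_L$ is birational to $L\times Z_b$ over the field of definition of $L$. Exactly one line through $b$ passes through a general point of $\bP^m$. We therefore obtain a dominant rational map $Z\dashrightarrow Z_b$ over $k$.
\end{proof}

Suppose that the second alternative holds, and fix $e>r(\dim Z+2)$. Let $\cH$ be the space of $(m+1)$-tuples of binary forms of degree $e$ without common zero. We regard its points as morphisms $\vp:\bP^1\to\bP^m$ and we put $Z_\vp=Z\times_{\bP^m}\bP^1$.

\begin{lemma}\label{LemCurve}
Let $\Omega\supset k$ be a field and let $\vp\in\cH(\Omega)$ be generic over $k$. Let $Y\subset Z_\vp$ be a geometrically integral subvariety which dominates $\bP^1_\Omega$ and whose image in the $k$-scheme $Z$ is dense. Then $Y$ is of general type.
\end{lemma}

\begin{proof}
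Let $\cZ=\{(\vp,t,z):\vp(t)=f(z)\}\subset\cH\times\bP^1\times Z$. The projection $\cZ\to\bP^1\times Z$ is smooth. Hence $Z_\vp$ is smooth, and $K_{Z_\vp/\bP^1}$ is the pull-back of $K_{Z/\bP^m}$. We replace $Y$ by a resolution and denote by $P$ the class of a point of $\bP^1$.

The sheaf $E_r$ is locally free outside codimension two. Its pull-back under a degree $e$ cover of a general line has all its summands of degree at least $e$. This is an open condition, so it holds for $\vp^*E_r$. Consequently the sections of $rK_{Z_\vp/\bP^1}-(e-1)P$ embed the preimage of a dense open subset of $Z$ defined over $k$. This preimage meets $Y$, so that
\begin{equation}\label{big}
rK_{Z_\vp/\bP^1}-(e-1)P\quad\text{is big on }Y.
\end{equation}

We now argue as in \cite{Ein,Voi}. Spread $Y$ out to a smooth projective family $\cY\to\Sigma$, with $\Sigma\to\cH$ dominant and a morphism $\cY\to\cZ$ over $\cH$. By hypothesis $\cY$ dominates $Z$. After enlarging the family by the reparametrizations of $\bP^1$, it dominates $\bP^1\times Z$. Since $\dim\cH\geq\dim Z+1$, this remains true when $\Sigma$ is replaced by a very general complete intersection of dimension $\dim\cH$. We may thus assume that $\Sigma\to\cH$ is \'etale, and that $Y$ is a general fibre.

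On $Z_\vp$, the relative tangent bundle of $\cZ\to\bP^1\times Z$ is the pull-back of
$$M=\ker\big(H^0(\cO(e))^{m+1}\otimes\cO_{\bP^1}\to\vp^*T_{\bP^m}\big).$$
This is an extension of $\cO$ by copies of $\cO(-1)$, so $M(1)$ is globally generated. Since $\cY$ dominates $\bP^1\times Z$, the bundles $T_\cY$ and $M$ span $T_\cZ$ at a general point of $\cY$. If $c$ is the codimension of $Y$ in $Z_\vp$, the map $\det T_\cY\otimes\bigwedge^cM\to\det T_\cZ$ is therefore nonzero on $Y$. This gives
$$K_Y\geq K_{Z_\vp}-cP=K_{Z_\vp/\bP^1}-(c+2)P.$$
As $e-1\geq r(c+2)$, it follows from \eqref{big} that $K_Y$ is big.
\end{proof}

\subsection{A uniformity lemma}

Let $k^*$ be the ultrapower of $k$ along a non-principal ultrafilter on $\mathbb N$. The next lemma is a reformulation of the uniformity argument of \cite{CHM,AV}. It uses Abramovich's theorem \cite[Theorem 0.1]{Abr}: for a smooth family of positive dimensional varieties of general type over an irreducible complex base, some fibre power dominates a positive dimensional variety of general type.

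\begin{lemma}\label{LemUltra}
Assume {\rm (BL)}. If $Y$ is a positive dimensional variety of general type over $k^*$, then $Y(k^*)$ is not Zariski dense.
\end{lemma}

\begin{proof}
We may assume that $Y$ is smooth and projective. It comes from the generic fibre of a smooth projective family $\cY\to\Sigma$ of varieties of general type, where $\Sigma$ is a $k$-variety with $k(\Sigma)\subset k^*$. Since $k$ is algebraically closed in $k^*$, the variety $\Sigma$ is geometrically integral.

Suppose that $Y(k^*)$ is dense. Then for each $l$, every nonempty open subset of the fibre power $\cY^l_\Sigma$ has a $k^*$-point, hence a $k$-point by \L o\'s's theorem. So $\cY^l_\Sigma(k)$ is dense. For a suitable $l$ this variety has a quotient of general type over a finite extension of $k$, which contradicts (BL).
\end{proof}

\subsection{Proof of Proposition \ref{PropAverage}}

In the first alternative of Lemma \ref{LemDichotomy}, the set $Z(k)$ is not dense by (BL) and there is nothing to prove. We assume the second one.

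\begin{claim}\label{ClaimUniform}
There are dense open subsets $Z^\circ\subset Z$ and $\cH^\circ\subset\cH$ and an integer $C$ such that, for every $\vp\in\cH^\circ(k)$, at most $C$ points $t\in\bP^1(k)$ satisfy $\vp(t)\in f(Z^\circ(k))$.
\end{claim}

\begin{proof}
Since $k$ is countable, there are decreasing sequences $(Z_i)$ and $(\cH_i)$ which are cofinal among the dense open subsets of $Z$ and of $\cH$. If the claim fails, we find $\vp_i\in\cH_i(k)$ and points $(t_{ij},z_{ij})\in Z_{\vp_i}(k)$ for $1\leq j\leq i$, with $z_{ij}\in Z_i(k)$ and with $t_{i1},\dots,t_{ii}$ distinct.

In the ultrapower we obtain $\vp\in\cH(k^*)$ and points $(t_j,z_j)\in Z_\vp(k^*)$ for all $j\geq 1$. The $t_j$ are distinct, and $\vp$ and each $z_j$ are generic over $k$. Some irreducible component $Y$ of the Zariski closure of these points dominates $\bP^1$. It has a dense set of $k^*$-points, so it is geometrically integral. It contains one of the points, so its image in $Z$ is dense. By Lemma \ref{LemCurve} it is of general type, contradicting Lemma \ref{LemUltra}.
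\end{proof}

Let $Q$ be a nonzero polynomial in the coefficients of $\vp$ whose non-vanishing locus lies in $\cH^\circ$. Choose $\psi\in\cO_k[t]^{m+1}$ of degree at most $e$, with $\psi(0)=0$, such that the polynomial $b\mapsto Q(b+\psi)$ on $k^{m+1}$ is nonzero. Fix a norm on the lattice $\cO_k^{m+1}$, which has rank $R=(m+1)[k:\bQ]$. Let $A_N$ be the set of its nonzero vectors $a$ with $|a|\leq N$ and $[a]\in f(Z^\circ(k))$.

To each pair $(a,t)$, with $a\in A_N$ and $t$ an integer in $[1,N^{1/e}]$, associate the vector $b=a-\psi(t)$. It has norm $O(N)$. By Claim \ref{ClaimUniform}, a vector $b$ with $Q(b+\psi)\neq0$ arises from at most $C$ pairs. There are $O(N^{R-1})$ other vectors $b$, and each arises from at most $N^{1/e}$ pairs. Hence
$$\#A_N=O(N^{R-1/e}).$$
Every point of $\bP^m(k)$ of height at most $T$ has an integral representative of norm $O(T^{1/[k:\bQ]})$. Therefore $f(Z^\circ(k))$ is negligible, with $\delta=1/(e[k:\bQ])$. \qed

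\section{Subvarieties of the generic hypersurface}\label{SecGeneric}

\subsection{Statements}

Let $B$ be the projective space of hypersurfaces of degree $d$, let $K=k(B)$, and let $\cX\subset\bP^n\times B$ be the universal hypersurface. A subvariety of $X_K$ is called \emph{invariant} if its closure in $\cX$ is stable under $G=GL(V)$.

\begin{proposition}\label{PropLines}
If $n\geq 2$, $d\geq n+2$ and $2d\geq 3n$, then every invariant geometrically integral subvariety $W\subset X_K$ has a quotient of general type.
\end{proposition}

\begin{proposition}\label{PropCurves}
The same conclusion holds if $d\geq(1+\ep)n$ and $n$ is large enough in terms of $\ep$.
\end{proposition}

\begin{proof}[Proof of Propositions \ref{PropLines} and \ref{PropCurves} $\Rightarrow$ Theorem \ref{thmC}]
Suppose that a geometrically integral $Z\subset X_K$ has no quotient of general type, and let $\cZ\subset\cX$ be its closure. Let $\widetilde Z$ be the generic fibre of the composition of the action map $G\times\cZ\to\cX$ with $\cX\to B$. It is fibred over $G_K$ with geometrically integral generic fibre, so it is geometrically integral. The closure $W$ of its image in $X_K$ is invariant, and therefore has a quotient of general type $W'$.

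The fibre of $\widetilde Z$ over $g\in G(k)$ is the twist of $Z$ by an automorphism of $K$, so it has no quotient of general type. But the general member of a covering family of positive dimensional subvarieties of $W'$ is of general type, and $G(k)$ is dense in $G_K$. Hence $\widetilde Z\dashrightarrow W'$ contracts the fibres over $G_K$. Then $W'$ is unirational, which is absurd.
\end{proof}

\subsection{Conormal spaces}

\begin{lemma}\label{LemDegree}
The degree of every subvariety of $X_K$ is divisible by $d$.
\end{lemma}

\begin{proof}
As $\cX$ is a projective bundle over $\bP^n$, its Chow ring is generated by the hyperplane classes of $\bP^n$ and of $B$. This ring surjects onto the Chow ring of $X_K$, where the second class vanishes.
\end{proof}

Let $\cC$ be a projective $k$-variety and let $\cW\subset\cC\times B$ be an integral subvariety which dominates both factors and has geometrically integral generic fibre $W$ over $B$. At a general point $(p,[F])$ of $\cW$, let $T\subset S_d$ be the tangent space at $F$ of the affine cone over the fibre $\cW_p\subset B$. We call $\nu_W=T^\perp\subset S^dV$ the \emph{conormal space}. Its dimension is $\dim\cC-\dim W$.

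We always work on a smooth projective model of $W$ on which the rational maps under consideration are morphisms, and $K_W$ denotes the canonical class of this model. In particular $\nu_W^*$ is a locally free quotient of $S_d\otimes\cO$. The following is a form of Ein's inequality \cite{Ein}.

\begin{lemma}\label{LemEin}
If $\cC\to P$ is a finite surjective morphism onto a smooth variety, then $K_W\geq K_P+c_1(\nu_W^*)$.
\end{lemma}

\begin{proof}
Replace $\cW$ by a suitable resolution. On $W$, the differential $T_\cW\to T_P\oplus T_B$ is injective, and its cokernel $\mathcal N$ has first Chern class $K_W-K_P$. Since $\cW$ dominates $P$, the trivial bundle $T_B$ generically surjects onto $\mathcal N$, and its image in $\mathcal N/\text{torsion}$ is $\nu_W^*$.
\end{proof}

From now on $W\subset X_K$ is invariant and geometrically integral, and $\cC=\bP^n$. By Lemma \ref{LemDegree}, $\dim W\geq1$. Let $x$ be the tautological point of $\bP^n$ over $K(W)$, let $H$ be the hyperplane class, and put
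$$\gamma=d-n-1,\qquad M_j=\ker(S_j\otimes\cO\to\cO(jH)).$$
The bundle $M_j(H)$ is globally generated. We have $x^d\in\nu_W$, and $N=(\nu_W/x^d)^*=M_d/T$ has rank $q\leq n-2$. Lemma \ref{LemEin} reads
\begin{equation}\label{EinW}
K_W\geq\gamma H+c_1(N).
\end{equation}

Both propositions are proved by attaching a curve to the point $x$.

\begin{lemma}\label{LemImage}
Let $\Gamma\subset\bP^n$ be a reduced curve of degree less than $d$, defined over $K(W)$ and containing $x$. Let $W'$ be the image over $K$ of the induced rational map from $W$ to the Chow variety, and let $\nu_{W'}$ be its conormal space, $\cC$ being the closure of the image of $\cW$ in the Chow variety.
\begin{enumerate}
\item We have $\dim W'>0$.
\item Let $T_\Gamma\subset T$ be the subspace along which $\Gamma$ is stationary. Then $\nu_{W'}$ has codimension at most one in $T_\Gamma^\perp$. In particular $\nu_W\cap\nu_{W'}$ has codimension at most one in $\nu_W$.
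\end{enumerate}
\end{lemma}

\begin{proof}
If $W'$ were a point, then $\Gamma$ would be defined over $K$ and would contain $W$, contradicting Lemma \ref{LemDegree}. By generic smoothness, $\nu_{W'}^\perp$ is the image in $S_d$ of the space of tangent vectors $(\dot x,\dot F)$ to the cone over $\cW$ along which $\Gamma$ is stationary. When $\Gamma$ is fixed, $x$ moves in a curve. The condition $\dot x=0$ therefore has codimension at most one, and it defines $T_\Gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{PropLines}}

Take general forms $G_1,G_2,\ldots\in S_{d-1}$ and let $N_i\subset N$ be the image of $G_1M_1+\dots+G_iM_1$. Let $s$ be the first index for which $N_s$ has rank $q$. The ranks $r_i$ of $N_i/N_{i-1}$ satisfy
$$r_1\geq\dots\geq r_s\geq1,\qquad r_1+\dots+r_s=q.$$
The generic kernel of $G_i:M_1\to N_i/N_{i-1}$ is the space of linear equations of an $r_i$-plane $\Lambda_i$ through $x$. If $\sigma_i$ denotes the Pl\"ucker class of $\Lambda_i$, then $c_1(N_i/N_{i-1})\geq\sigma_i-H$. By \eqref{EinW},
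$$K_W\geq(\gamma-s)H+\sigma_1+\dots+\sigma_s.$$
Our hypotheses say that $\gamma\geq1$ and $2\gamma\geq n-2$. There are three cases.

\medskip
\emph{Case 1: $s<\gamma$.} Then $K_W$ is big.

\medskip
\emph{Case 2: $s=\gamma$.} Then $K_W\geq\sigma_s$ and $r_s\leq q/s\leq2$. Suppose that $W$ is not of general type. A general fibre of its Iitaka fibration has positive dimension and Kodaira dimension zero, and $\Lambda_s$ is constant on it. So $r_s=2$, and the geometric generic hypersurface contains a plane curve of geometric genus one. In particular $n\geq4$ and $d\geq6$.

The planes of $\bP^n$ depend on $3(n-2)$ parameters. As $\binom{d+2}2>3(n-2)$, the hypersurface contains no plane, so the degree $e$ of the curve satisfies $3\leq e\leq d$. In a given plane, the integral curves of degree $e$ and genus one depend on $3e$ parameters, and each imposes $ed-e(e-3)/2$ conditions on $S_d$. By concavity in $e$, the difference satisfies
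$$\frac{e(2d-e-3)}2\geq\min\Big\{3(d-3),\frac{d(d-3)}2\Big\}=3(d-3)>3(n-2).$$
Hence no such curve exists, and $W$ is of general type.

\medskip
\emph{Case 3: $s>\gamma$.} Then $2s\geq n\geq q+2$, so $s\geq 2$ and $r_{s-1}=r_s=1$. The next two claims follow the arguments of \cite{Voi,Pac,CR}.

\begin{claim}\label{ClaimLine}
There is a line $\ell$ through $x$, depending rationally and equivariantly on the point of $\cW$, such that $\Pi=\nu_W\cap S^d\ell$ has dimension $s+1$.
\end{claim}

\begin{proof}
We work at a general point, and write $\ell$ also for the corresponding plane in $V$. Let $\lambda$ span $(N/N_{s-1})^*$. For $i\leq s-1$, the quotient of $N$ by the $G_aM_1$ with $a\leq s-1$, $a\neq i$, has dimension two. Multiplication by $S_{d-1}$ gives a linear space of maps of rank at most one from $M_1$ to this quotient. These maps are jointly surjective, so they have a common kernel of codimension one. This kernel is $I_{\ell_i}(1)$ for a line $\ell_i$ through $x$ which does not depend on $G_i$.

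Now $\lambda$ vanishes on every $I_{\ell_i}(d)$. If two of these lines were distinct, $\lambda$ would vanish on $M_d$. So they all coincide with one line $\ell$, which is independent of all the $G_i$.

Since $M_1/I_\ell(1)$ has dimension one, a general $G_a$ imposes exactly one condition on any given nonzero subspace of $\Pi/x^d$. After $s-1$ such conditions, the span of $\lambda$ remains. Thus $\dim\Pi/x^d=s$.
\end{proof}

Fix $x$, and write locally $\ell=\langle x,v(F)\rangle$. The differential of $v$ defines a map $\psi:T\to V/\ell$ with kernel $T_\ell$. It is surjective, because the stabilizer of $x$ acts transitively on the lines through $x$.

\begin{claim}\label{ClaimBracket}
The map $\psi$ vanishes on $T_0=T\cap I_\ell(d)$.
\end{claim}

\begin{proof}
A local section of $\Pi$ has the form $\lambda=P_F(x,v(F))$, with $P_F$ a binary form of degree $d$. It restricts to the zero $1$-form on the cone over $\cW_x$. Taking the exterior derivative gives $(\partial_u\lambda)(u')=(\partial_{u'}\lambda)(u)$ for $u,u'\in T$. Let $\lambda'\in S^{d-1}\ell$ be the partial derivative of $P_F$ in its second variable. For $u,u'\in T_0$ the identity becomes
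\begin{equation}\label{bracket}
\langle\lambda'\psi(u),u'\rangle=\langle\lambda'\psi(u'),u\rangle.
\end{equation}

Let $E=\psi(T_0)$ and $g=\dim E$. The map $\lambda\otimes w\mapsto\lambda'w$ embeds $(\Pi/x^d)\otimes E$ into $S^dV/S^d\ell$. Dually, $I_\ell(d)$ surjects onto a space of dimension $sg$. By Claim \ref{ClaimLine}, $T_0$ has codimension $q-s$ in $I_\ell(d)$, so its image has dimension at least $sg-(q-s)$. By \eqref{bracket}, $T_0\cap\ker\psi$ maps to zero, so this image has dimension at most $g$. Hence $g(s-1)\leq q-s\leq s-2$, and $g=0$.
\end{proof}

The image of $T$ in $S_d/I_\ell(d)$ has codimension $s+1$. By Claim \ref{ClaimBracket}, that of $T_\ell$ has codimension $s+n$. Let $W'$ be the image of $W$ in the Grassmannian of lines. By Lemma \ref{LemImage}, $\dim W'>0$ and
$$\rho:=\dim(\nu_{W'}\cap S^d\ell)\geq s+n-1\geq n+1.$$

Let $\sigma$ be the Pl\"ucker class. The bundle $\nu_{W'}^*$ has rank at most $2n-3$. It is an extension of a rank $\rho$ quotient of $S^d\ell^*$ by a quotient of $I_\ell(d)$. The bundle $I_\ell(d)\otimes\cO(\sigma)$ is globally generated. So is $\bigwedge^\rho S^d\ell^*\otimes\cO(-\binom\rho2\sigma)$, because both entries of every weight of $\bigwedge^\rho S^d\ell^*$ are at least $\binom\rho2$. Lemma \ref{LemEin}, applied to the Grassmannian, gives
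$$K_{W'}\geq\Big(\binom\rho2-(2n-3-\rho)-(n+1)\Big)\sigma=\Big(\binom{\rho+1}2-3n+2\Big)\sigma.$$
The coefficient is at least $(n^2-3n+6)/2>0$. So $W'$ is of general type. \qed

\subsection{Proof of Proposition \ref{PropCurves}}

We use slopes with respect to a movable class, that is, a real curve class which is nonnegative on effective divisors. Harder--Narasimhan filtrations exist, and tensor products of semistable sheaves are semistable modulo torsion \cite{GKP}. Our classes are Galois invariant, so these filtrations are defined over $K$.

We may assume that $\ep\leq 1$. Put $c=\ep/4$ and $j_0=\lceil2/c\rceil$. The word \emph{bounded} and the symbol $O(\cdot)$ refer to bounds depending only on $\ep$, and $n$ is large in terms of $\ep$. We may assume that $W$ is not of general type.

\subsubsection{Construction of a curve}

Since $K_W$ is not big, there is a nonzero movable class $\alpha$ with $K_W\cdot\alpha\leq0$. We average it under the Galois group and normalize it by $H\cdot\alpha=1$. By \eqref{EinW}, $\deg N\leq-\gamma$.

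Let $N'$ be the quotient of $N$ formed by the Harder--Narasimhan pieces of slope at most $-c$. All slopes of $N$ are at least $-1$, so $-\gamma\geq-\rk N'-cn$. Hence $\rk N'\geq\ep n/2$.

Let $J_j\subset M_j$ be the largest subsheaf all of whose slopes exceed $-c$. Then $S_1J_j\subset J_{j+1}$, so the generic fibres form a homogeneous ideal $J\subset S\otimes K(W)$. The map $J_d\to N'$ vanishes, and therefore
\begin{equation}\label{many}
\dim(\nu_W\cap J_d^\perp)\geq\ep n/2.
\end{equation}
The quotient of $S_j\otimes\cO$ by $J_j$ has nonnegative degree, so $\deg(M_j/J_j)\geq-j$. The slopes of $M_j/J_j$ are at most $-c$. Thus
\begin{equation}\label{Hilbert}
\operatorname{codim}J_j\leq1+j/c.
\end{equation}

Let $J'$ be the ideal generated by $J_1,\dots,J_{j_0}$. A surface imposes at least $\binom{j_0+2}2>1+j_0/c$ conditions in degree $j_0$, so $J'$ defines a scheme of dimension at most one. Let $\Gamma_1,\dots,\Gamma_t$ be its one-dimensional irreducible components over $K(W)$, with their reduced structure.

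\begin{claim}\label{ClaimThrough}
Each $\Gamma_i$ contains $x$.
\end{claim}

\begin{proof}
Suppose that $x\notin\Gamma_i$. Let $R\subset S$ be the subring generated by three general linear forms over $k$. Let $g\in R_e\otimes K(W)$ be the equation of the corresponding plane projection of $\Gamma_i$. Then $g(x)\neq0$. The saturated subsheaf $\cL\subset R_e\otimes\cO$ spanned by $g$ has degree at most zero.

The sheaf $M_{j_0}\cap(R_{j_0}\otimes\cO)$ has degree at least $-j_0$ and rank $j_0(j_0+3)/2$. Its slope exceeds $-c$, so its maximal destabilizing subsheaf $E$ lies in $J_{j_0}$.

Let $g^b$ be the largest power of $g$ dividing all elements of $E$. By Gauss's lemma, $E=\cL^b\cdot E'$ outside codimension two, with $E'\subset R_{j_0-be}\otimes\cO$. Since $g(x)\neq0$, we have $E'\subset M_{j_0-be}$. Since $\deg\cL\leq0$, the slopes of $E'$ exceed $-c$. So $E'\subset J_{j_0-be}$, and its elements vanish on $\Gamma_i$. They are then divisible by $g$, contradicting the choice of $b$.
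\end{proof}

Let $\fq_i$ be the primary component of $J'$ along $\Gamma_i$. For $I\subset\{1,\dots,t\}$ put $\fq_I=\bigcap_{i\in I}\fq_i$, the empty intersection being the unit ideal.

By \eqref{Hilbert}, modulo linear forms $J'$ is an ideal generated in bounded degree in a bounded number of variables. The classical bounds for primary decomposition \cite{Sei} show that $t$, the degrees and regularities of the $\fq_I$, and the dimension of $(\fq_{\{1,\dots,t\}}/J')_d$ are bounded. They also give a bounded integer $a$ such that $I_{\Gamma_i}^a\subset\fq_i$ for all $i$.

Put $D(I)=\dim(\nu_W\cap(\fq_I)_d^\perp)$, so that $D(\varnothing)=0$. By \eqref{many}, $D(\{1,\dots,t\})\geq\ep n/4$, and in particular $t\geq1$. Let $\theta=\ep/(4t)$, and choose a minimal nonempty $I$ with $D(I)\geq|I|\theta n$. Then
\begin{equation}\label{jump}
D(I)-D(I\setminus\{i\})\geq\theta n\qquad\text{for every }i\in I.
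\end{equation}

Let $\Gamma=\bigcup_{i\in I}\Gamma_i$. Its degree $e$ is bounded, and it contains $x$ by Claim \ref{ClaimThrough}. Let $W'$ and $\cC$ be as in Lemma \ref{LemImage}. Then $\dim W'>0$. A curve of bounded degree spans a linear space of bounded dimension, so $\dim\cC=O(n)$.

\subsubsection{Positivity of the quotient}

We show that $W'$ is of general type. Let $A$ be the hyperplane class of the Chow embedding of $\cC$. A general linear projection $\cC\to\bP^{\dim\cC}$ is finite, so Lemma \ref{LemEin} gives
$$K_{W'}\geq c_1(\cR)-(\dim\cC+1)A,\qquad\text{where }\cR=\nu_{W'}^*.$$
Since $A$ is big on $W'$ and $\dim\cC=O(n)$, the following claim completes the proof.

\begin{claim}
There is $c'>0$, depending only on $\ep$, such that $c_1(\cR)-c'n^2A$ is pseudo-effective.
\end{claim}

\begin{proof}
It suffices to check this after pull-back to a model of $W$, against an arbitrary Galois invariant movable class $\beta$. Degrees now refer to $\beta$, and we put $\eta=A\cdot\beta\geq0$.

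Let $R\subset S$ be generated by three general linear forms over $k$, and let $g\in R_e\otimes K(W)$ be the reduced equation of the projection of $\Gamma$. The coefficients of $g$ are linear forms in the Chow coordinates. They vanish simultaneously only where the cycle meets the centre of projection, which happens in codimension at least two. So the saturated subsheaf $\cL$ spanned by $g$ has degree $-\eta$.

The quotient $(R_e\otimes\cO)/\cL$ has degree $\eta$ and bounded rank $h$. Let $U/\cL$ be its maximal destabilizing subsheaf. It is semistable of slope at least $\eta/h$. For $a\leq m\leq d/(2e)$, consider the subsheaves of $\cR$
$$\cR_0=\text{image of }\cL^aS_{d-ae},\qquad\cR_1=\cR_0+\text{image of }U^mS_{d-me}.$$
The sheaf $\cR/\cR_1$ is globally generated, and $\deg\cR_0\geq-a\eta\rk\cR_0$. Outside codimension two, $\cR_1/\cR_0$ is filtered by quotients of direct sums of copies of $\cL^b\otimes(U/\cL)^{\otimes(m-b)}$ with $0\leq b<a$. Therefore
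\begin{equation}\label{degree}
\deg\cR\geq\Big(\frac{m-a}h\rk(\cR_1/\cR_0)-a\rk\cR\Big)\eta.
\end{equation}

It remains to bound $\rk(\cR_1/\cR_0)$ from below. In the generic fibre of $U$, choose $u$ not proportional to $g$. Then $u$ does not vanish on $\Gamma_i$ for some $i\in I$. So $u$ is not a zero divisor on the module
$$Q=\fq_{I\setminus\{i\}}/\fq_I\subset(S\otimes K(W))/\fq_i.$$
This module has bounded regularity, and its Hilbert polynomial is linear with bounded leading coefficient. Hence $u^mQ_{d-me}$ has codimension $O(m)$ in $Q_d$.

Let $\Pi=\nu_W\cap(\fq_I)_d^\perp$. By \eqref{jump}, the pairing between $Q_d$ and $\Pi$ has rank at least $\theta n$. By Lemma \ref{LemImage}, the pairing between $u^mS_{d-me}$ and $\Pi\cap\nu_{W'}$ thus has rank at least $\theta n-O(m)-1$. Since $g^a\in\fq_I$, the space $\Pi\cap\nu_{W'}$ annihilates $\cR_0$. Consequently
$$\rk(\cR_1/\cR_0)\geq\theta n-O(m)-1.$$
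Take $m=\lfloor c''n\rfloor$, with $c''>0$ small enough in terms of $\ep$ that the right-hand side is at least $\theta n/2$. As $\rk\cR\leq\dim\cC=O(n)$, inequality \eqref{degree} gives $\deg\cR\geq c'n^2\eta$.
\end{proof}

\section{Applications}\label{SecApplications}

\subsection{Random hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{thmC}, the universal hypersurface $\cX\to B$ satisfies the hypothesis of Theorem \ref{thmB}. So the image of $\cX(k)$ in $B(k)$ is negligible.
\end{proof}

Sarnak and Wang \cite{SW} gave conditional examples of smooth hypersurfaces whose failure of the Hasse principle is not explained by the Brauer--Manin obstruction. As Poonen and Voloch observed, their conjecture makes this behaviour typical.

\begin{corollary}
Assume {\rm (BL)}, and let $(n,d)$ be as in Theorem \ref{thmA}. Then almost all everywhere locally soluble hypersurfaces of degree $d$ in $\bP^n_{\bQ}$ violate the Hasse principle. If $n\geq4$, almost all of them have no Brauer--Manin obstruction.
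\end{corollary}

\begin{proof}
The everywhere locally soluble hypersurfaces have positive density \cite[Theorem 3.6]{PV}. For $n\geq4$, the Brauer group of a smooth hypersurface comes from $\bQ$ \cite[Appendix A]{PV}. Now apply Theorem \ref{thmA}.
\end{proof}

\subsection{Specialization of rational points}

\begin{corollary}
Assume {\rm (BL)}. Let $U\to\bP^m$ be a morphism of quasi-projective varieties over $k$, and let $K=k(\bP^m)$. Suppose that every positive dimensional integral subvariety of the geometric generic fibre is of general type. Then $U_K(K)$ is finite, and for all $b\in\bP^m(k)$ outside a negligible set, every point of $U_b(k)$ is the specialization of a point of $U_K(K)$.
\end{corollary}

\begin{proof}
The field $K$ embeds into $k^*$ over $k$. By Lemma \ref{LemUltra}, the Zariski closure of $U_K(K)$ has no component of positive dimension, so $U_K(K)$ is finite. Remove the closures of these points from $U$ and apply Theorem \ref{thmB}.
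\end{proof}

This applies for instance to every family of curves of genus at least two over $\bP^m$, and to every family whose generic fibre is smooth and projective with ample cotangent bundle.

\end{document}
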